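# Uniqueness of the Free Energy Minimizer for the Two-Dimensional Coulomb Gas with $\beta<4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Leblé–Serfaty free energy of the two-dimensional Coulomb gas has exactly one minimizer among stationary point processes at every inverse temperature $0<\beta<4$, where $\beta=2$ is the Ginibre value. The minimizer is isotropic and weakly mixing, and the minimal free energy is continuously differentiable in this range. These results follow from an exponential concentration inequality for spatial averages of local observables, valid for all confining potentials with Laplacian bounded from above. The proof splits the Boltzmann weight into two Lorentzian factors.

## 1. Introduction

At the microscopic scale, the two-dimensional Coulomb gas is governed by a free energy functional on stationary point processes, introduced by Leblé and Serfaty [LS17]. Its minimizers are the thermodynamic phases of the gas. The question of their uniqueness is raised in [LS17, Section 1] and in [AS21, Section 1]. Simulations indicate a single fluid phase up to $\beta\approx140$, see [CLWH82, Lew22], but the classical uniqueness criteria do not apply to the logarithmic interaction. For every $0<\beta<4$, we show

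- that the free energy has a unique minimizer;
- that there is neither crystalline order nor latent heat; and
- that spatial averages of local observables concentrate exponentially in the number of particles.

### 1.1. Main Results

#### 1.1.1. Setting

Let $\Gamma$ be the space of locally finite counting measures on $\mathbb R^2$, with the vague topology. We write $\xi(f)=\int f\,\mathrm d\xi$ and let $\Theta_u\xi$ be the translate of $\xi$ by $-u$. The set $\mathcal P_s(\Gamma)$ of translation-invariant probability measures on $\Gamma$ carries the weak topology.

For $\kappa>0$, let $\mathcal Q_\kappa$ be the class of potentials $Q\in C^2(\mathbb R^2)$ such that $\Delta Q\le\kappa$ and $Q(x)/\log|x|\to\infty$ as $|x|\to\infty$. The *Coulomb gas* with $N\ge2$ particles is the probability measure
$$
\mathbb P_N(\mathrm dx_1\cdots\mathrm dx_N)\ \propto\ \prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^Ne^{-Q(x_i)}\,\mathrm dx_i. \tag{1.1}
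$$
We identify $(x_1,\dots,x_N)$ with $\xi=\sum_i\delta_{x_i}$. For the standard choice $Q_\beta(x)=\frac{\pi\beta}2|x|^2$, the particles fill the centered disc $\Sigma_N$ of area $N$ with density one.

The *free energy* of $P\in\mathcal P_s(\Gamma)$ is
$$
\mathcal F_\beta(P)=\frac\beta2\,\mathbb W(P)+\operatorname{ent}(P).
$$
Here $\mathbb W(P)$ is the mean renormalized Coulomb energy per unit volume in a neutralizing background of density one, denoted $\widetilde{\mathbb W}(P,1)$ in [LS17]. It is finite only if $P$ has intensity one. The term $\operatorname{ent}(P)$ is the specific relative entropy with respect to the Poisson process of intensity one. All that we use about these functionals is recorded in Theorem 2.2.

#### 1.1.2. Uniqueness and Concentration

**Theorem 1.1 (Uniqueness).** *For every $0<\beta<4$, the functional $\mathcal F_\beta$ has exactly one minimizer $P_\beta$ in $\mathcal P_s(\Gamma)$.*

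Uniqueness excludes the usual signs of freezing.

**Theorem 1.2 (No crystalline order, no latent heat).**

*(i) For $0<\beta<4$, the process $P_\beta$ is invariant under all isometries of $\mathbb R^2$ and weakly mixing under translations.*

*(ii) The map $\beta\mapsto P_\beta$ is continuous on $(0,4)$. The function $\mathsf f(\beta)=\min\mathcal F_\beta$ is continuously differentiable there, with $\mathsf f'(\beta)=\frac12\mathbb W(P_\beta)$.*

Both theorems follow from an inequality for finite $N$. Given $0\le f\in C_c^\infty(\mathbb R^2)$, a point $u\in\mathbb R^2$ and a bounded Borel set $\Lambda$, put
$$
f_u=f(\cdot-u),\qquad G_u(\xi)=e^{-\xi(f_u)},\qquad S_\Lambda(\xi)=\int_\Lambda G_u(\xi)\,\mathrm du.
$$

**Theorem 1.3 (Exponential concentration).** *Let $0<\beta<4$, let $\kappa,A,t>0$, and let $0\le f\in C_c^\infty(\mathbb R^2)$. There are $c,C>0$, depending only on these data, such that*
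$$
\mathbb P_N\big(|S_\Lambda-\mathbb E_NS_\Lambda|\ge tN\big)\le Ce^{-cN}
$$
*for all $N\ge2$, all $Q\in\mathcal Q_\kappa$ and all Borel sets $\Lambda\subset[-A\sqrt N,A\sqrt N]^2$.*

The potential in Theorem 1.3 may depend on $N$ and may oscillate on the scale of the interparticle distance. We make no claim for $\beta\ge4$. Remark 6.1 explains where the proof stops.

#### 1.1.3. Connection to the Literature

Leblé and Serfaty [LS17] obtained $\mathcal F_\beta$ from a large deviation principle for the empirical field. Armstrong and Serfaty [AS21] extended this principle down to microscopic averaging scales. Leblé [Leb24] showed that local limit points of the gas are translation-invariant, number-rigid and satisfy DLR equations. These results hold at all temperatures and do not determine the number of phases.

For the log-gas on the line, Erbar, Huesmann and Leblé [EHL21] proved uniqueness at every $\beta$ by displacement convexity, which relies on the ordering of the particles. In the plane, Boursier and Leblé [BL26] recently established the existence of a fluid phase, in which the minimizer is unique and the local point processes converge. To our knowledge, the available uniqueness results stop at or near the determinantal value $\beta=2$. Our proof does not use them.

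Our algebraic tool is the theory of Lorentzian, or strongly log-concave, polynomials of Brändén and Huh [BH20] and of Anari, Liu, Oveis Gharan and Vinzant [ALOV24]. The latter work shows that determinantal weights raised to a power at most one are strongly log-concave, which covers discretizations of (1.1) for $\beta\le2$. Zhang [Zha26] used this property for Gaussian $\beta$-ensembles. It fails for $\beta>2$.

The device of pairing one Lorentzian polynomial with the dual of another comes from work on common bases of two matroids [AOV21]. In [OAI26] it is used to compare the total weights of configurations with defects, and our Lemma 4.1 is an inequality of the same kind.

Three further ideas have earlier sources. Lemma 5.1 uses isotropic averaging, developed for Coulomb gases by Thoma [Tho24] following an argument of Lieb. Decay of the kernel $\gamma$ below was predicted by Girvin and MacDonald [GM87]. Perturbing an interaction in order to produce long-range order is a theme of Israel's work [Isr79].

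### 1.2. Proof Idea

#### 1.2.1. Two Lorentzian Factors

The square root of the weight in (1.1) has exponent $\beta/2<2$. On a finite set of sites, both this square root and its particle–hole dual are Lorentzian. Contracting one against the other and removing the discretization gives
$$
\Big|\sqrt{\rho_2(x,y)}-\sqrt{\rho(x)\rho(y)}\Big|\le C\gamma(x,y).
$$
Here $\rho$ and $\rho_2$ are the first two correlation functions. The kernel $\gamma$ is the Hellinger overlap between the weights of the remaining particles when one particle is placed at $x$ and when it is placed at $y$.

#### 1.2.2. Decay of the Overlap

When a particle moves from $x$ to $y$, the energy changes by a function of $y$, a function of $x$, and a multiple of $\log|x-y|$. The first two terms cannot cancel the third on a positive proportion of the dyadic scales. Hence $\gamma$ is small on average, and block averages of local observables have small variance.

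#### 1.2.3. From Variance to Large Deviations

Small variance does not exclude a second phase of probability $e^{-o(N)}$. To detect such a phase, we add a weak finite-range interaction that rewards every block average for deviating from its mean. Since $\beta/2$ is strictly less than $2$, the perturbed gas still has two Lorentzian factors, so its block variances are still small. Jensen's inequality converts this into an exponential moment bound for the original gas.

## 2. Preliminaries

From now on $0<\beta<4$ and $\alpha=\beta/2$. We write $B_r(x)$ for an open disc, $B_r=B_r(0)$, and $|\cdot|$ for area or cardinality.

### 2.1. Perturbed Gases

For a function $U$ of finite configurations, let $D_xU(\xi)=U(\xi+\delta_x)-U(\xi)$. A real symmetric kernel $\mathsf K$ is of *negative type* if $\sum_{i,j}c_ic_j\mathsf K(x_i,x_j)\le0$ for all finite families of points $x_i$ and real numbers $c_i$ with $\sum_ic_i=0$.

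**Definition 2.1 (Admissible perturbation).** A function $U$ of finite configurations is *admissible* if it is continuous in the positions of the points and, for every finite $\xi$,

**(B)** $|D_xU(\xi)|\le1$ for all $x$;

**(N)** the kernel $(x,y)\mapsto|x-y|^\alpha\exp\big(D_xD_yU(\xi)\big)$ is of negative type.

For admissible $U$, let $\mathbb P_N^U$ be the probability measure with density
$$
p(x_1,\dots,x_N)=\frac1Z\,e^{U(\xi)}\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-Q(x_i)}.
$$
Its correlation functions and its *overlap* are
$$
\rho(x)=N\int p(x,Y)\,\mathrm dY,\qquad \rho_2(x,y)=N(N-1)\int p(x,y,Y)\,\mathrm dY,
$$
$$
\gamma(x,y)=N\int\sqrt{p(x,Y)\,p(y,Y)}\,\mathrm dY,
$$
where $Y$ stands for the remaining coordinates. These integrals are finite by (B) and the growth of $Q$. By Cauchy–Schwarz, $\gamma(x,y)\le\sqrt{\rho(x)\rho(y)}$.

### 2.2. Free Energy and Large Deviations

The *empirical field* of a configuration is $\operatorname{Emp}_N=\frac1N\int_{\Sigma_N}\delta_{\Theta_u\xi}\,\mathrm du$.

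**Theorem 2.2 ([LS17]).**

*(i) The maps $\mathbb W,\operatorname{ent}:\mathcal P_s(\Gamma)\to(-\infty,\infty]$ are affine, lower semicontinuous and bounded from below. The sublevel sets of $\operatorname{ent}$ are compact, and $\mathcal F_\beta$ attains a finite minimum.*

*(ii) Let $Q=Q_\beta$. If $P$ minimizes $\mathcal F_\beta$ and $O$ is a weakly open set of probability measures on $\Gamma$ containing $P$, then*
$$
\lim_{N\to\infty}\frac1N\log\mathbb P_N(\operatorname{Emp}_N\in O)=0.
$$

For (i), see [LS17, Sections 2–4]. Part (ii) is the lower bound of [LS17, Theorem 1] for $V(x)=\pi|x|^2$, after dilation by $\sqrt N$. That theorem is a large deviation principle at speed $N$ for the empirical field tagged with the macroscopic position $u/\sqrt N\in\Sigma_1$. Its rate function at a tagged process $(P^x)_{x\in\Sigma_1}$ is $\int_{\Sigma_1}\mathcal F_\beta(P^x)\,\mathrm dx-\min\mathcal F_\beta$. This vanishes when $P^x=P$ for all $x$, and forgetting the tag is a continuous map.

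### 2.3. Lorentzian Polynomials

For a finite set $E$ and $T\subset E$, write $z^T=\prod_{e\in T}z_e$ and $\partial^T=\prod_{e\in T}\partial_{z_e}$. The following facts are contained in [BH20, Definition 2.6, Theorems 2.10, 2.25 and 2.30, Corollaries 2.11 and 2.32].

**Theorem 2.3 ([BH20]).**

*(i) Let $2\le n\le|E|$ and $\mathsf A(z)=\sum_{|T|=n}a(T)z^T$, with $a(T)>0$ for all $n$-element subsets $T$ of $E$. Then $\mathsf A$ is Lorentzian if, whenever $|T|=n-2$, the Hessian of $\partial^T\mathsf A$ has at most one positive eigenvalue.*

*(ii) The class of Lorentzian polynomials is closed under products, under directional derivatives with non-negative coefficients, and under linear substitutions with non-negative coefficients. The last operation includes setting variables to zero.*

*(iii) The Hessian of a Lorentzian polynomial of degree two has at most one positive eigenvalue.*

## 3. Concentration and Uniqueness

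We first derive Theorems 1.1 and 1.2 from Theorem 1.3. We then reduce Theorem 1.3 to two propositions, which are proved in Sections 4–6.

### 3.1. Consequences of the Concentration Inequality

*Proof of Theorem 1.1.* A minimizer $P$ exists by Theorem 2.2 (i). Take $Q=Q_\beta$ and $0\le f\in C_c^\infty(\mathbb R^2)$, and let $L_P(f)=\int e^{-\xi(f)}P(\mathrm d\xi)$. This is a weakly continuous function of $P$, and its value at $\operatorname{Emp}_N$ is $S_{\Sigma_N}/N$.

Fix $t>0$. By Theorem 2.2 (ii), the event $\{|S_{\Sigma_N}/N-L_P(f)|<t\}$ has probability $e^{-o(N)}$. By Theorem 1.3, for large $N$ it must therefore intersect the event $\{|S_{\Sigma_N}-\mathbb E_NS_{\Sigma_N}|<tN\}$. Hence $|\mathbb E_NS_{\Sigma_N}/N-L_P(f)|<2t$ for large $N$. As $t$ is arbitrary,
$$
L_P(f)=\lim_{N\to\infty}\frac1N\,\mathbb E_NS_{\Sigma_N}. \tag{3.1}
$$
The right-hand side does not depend on $P$. Since these Laplace functionals determine the law of a point process, the minimizer is unique. ∎

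*Proof of Theorem 1.2.* (i) For $Q=Q_\beta$, both $\mathbb P_N$ and $\Sigma_N$ are invariant under $O(2)$. By (3.1), so is $P_\beta$.

If $P_\beta$ is a proper convex combination of two stationary laws, then both are minimizers because $\mathcal F_\beta$ is affine. Both therefore equal $P_\beta$, which shows that $P_\beta$ is ergodic.

Consider the set of $k\in\mathbb R^2$ for which some non-zero $F\in L^2(P_\beta)$ satisfies $F\circ\Theta_u=e^{\mathrm ik\cdot u}F$ for all $u$. This set is countable, since $L^2(P_\beta)$ is separable and eigenfunctions for distinct $k$ are orthogonal. It is also rotation-invariant, so it equals $\{0\}$. By ergodicity every eigenfunction is constant, which is weak mixing.

(ii) The function $\mathsf f$ is finite and concave, hence continuous. Let $\beta_n\to\beta$ in $(0,4)$. Since $\mathbb W$ and $\operatorname{ent}$ are bounded from below, both remain bounded along $(P_{\beta_n})$. Every subsequence thus has a further subsequence along which
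$$
P_{\beta_n}\to P,\qquad\mathbb W(P_{\beta_n})\to w_*,\qquad\operatorname{ent}(P_{\beta_n})\to e_*.
$$
Lower semicontinuity gives $\mathbb W(P)\le w_*$ and $\operatorname{ent}(P)\le e_*$. On the other hand, $\frac\beta2w_*+e_*=\mathsf f(\beta)\le\mathcal F_\beta(P)$. Therefore $P=P_\beta$ and $w_*=\mathbb W(P_\beta)$. This proves that $P_\beta$ and $\mathbb W(P_\beta)$ are continuous in $\beta$.

Testing $\mathcal F_{\beta'}$ with $P_\beta$, and $\mathcal F_\beta$ with $P_{\beta'}$, shows that $(\mathsf f(\beta')-\mathsf f(\beta))/(\beta'-\beta)$ lies between $\frac12\mathbb W(P_\beta)$ and $\frac12\mathbb W(P_{\beta'})$. The formula for $\mathsf f'$ follows. ∎

### 3.2. Proof of Theorem 1.3

All squares below are half-open and parallel to the axes.

**Proposition 3.1 (Variance bound).** *There is $C_*=C_*(\beta,\kappa,f)$ with the following property. For all $N\ge2$, all $Q\in\mathcal Q_\kappa$, all admissible $U$, all Borel sets $\Lambda$, all integers $K\ge2$ and all squares $q$ of side $2^K$,*
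$$
\operatorname{Var}_N^U(S_{\Lambda\cap q})\le C_*\frac{\log^2K}K\,|q|^2.
$$

**Proposition 3.2 (Stability of negative type).** *Let $0<\alpha<2$ and $D\ge1$. There is $\varepsilon=\varepsilon(\alpha,D)>0$ with the following property. If $\psi\in C^\infty(\mathbb R^2\times\mathbb R^2)$ is real and symmetric, vanishes for $|x-y|\ge D$, and satisfies $\|\psi\|_{C^{10}}\le\varepsilon$, then $|x-y|^\alpha(1+\psi(x,y))$ is of negative type.*

It is essential that $C_*$ does not depend on $U$, because $U$ will be chosen after $K$.

*Proof of Theorem 1.3.* Let $\operatorname{supp}f\subset B_r$ and set $A_1=9A^2$. Choose $K\ge2$ such that $R=2^K>r$ and
$$
C_*\frac{\log^2K}K\le\frac{t^2}{18A_1^2}. \tag{3.2}
$$
By adjusting $C$, we may assume that $N$ is large in terms of $\beta,\kappa,A,t,f$. We can then cover $[-A\sqrt N,A\sqrt N]^2$ by $J$ disjoint squares $q$ of side $R$ with $JR^2\le A_1N$. Write $S_q=S_{\Lambda\cap q}\in[0,R^2]$, so that $S_\Lambda=\sum_qS_q$. For $\eta>0$ and $m\in\mathbb R^J$, define
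$$
U_m(\xi)=\frac\eta{R^2}\sum_q\big(S_q(\xi)-m_q\big)^2.
$$

*Step 1: admissibility.* We claim that for some $\eta=\eta(\beta,R,f)>0$, the function $U_m$ is admissible for every $m\in[0,R^2]^J$.

Expanding the square shows that $(S_q-m_q)^2-m_q^2$ is an integral of functions $e^{-\xi(g)}$ against a signed measure of total variation at most $3R^4$. Here $g=f_u$ or $g=f_u+f_v$ with $u,v\in q$. For such $g$,
$$
D_xe^{-\xi(g)}=e^{-\xi(g)}(e^{-g(x)}-1),\qquad D_xD_ye^{-\xi(g)}=e^{-\xi(g)}(e^{-g(x)}-1)(e^{-g(y)}-1).
$$
The prefactor lies in $[0,1]$. The function $e^{-g}-1$ is supported in $q+B_r$, and its $C^{10}$ norm is bounded in terms of $f$. Every point lies in at most nine of the sets $q+B_r$.

Consequently, $\phi(x,y)=D_xD_yU_m(\xi)$ is smooth and symmetric, it vanishes for $|x-y|\ge4R$, and
$$
\sup_x|D_xU_m(\xi)|+\|\phi\|_{C^{10}}\le C(f)\,\eta R^2,
$$
uniformly in $\xi$, $m$ and $\Lambda$. For small $\eta$ this gives (B). It also gives (N), by Proposition 3.2 with $\psi=e^\phi-1$ and $D=4R$. We fix such an $\eta$.

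*Step 2: centering.* The function $\Phi(m)=\log\mathbb E_Ne^{U_m}$ is smooth on $\mathbb R^J$ and tends to infinity with $|m|$. Let $m$ be a minimizer and put $U=U_m$. The equation $\nabla\Phi(m)=0$ reads
$$
m_q=\mathbb E_N^US_q\quad\text{for all }q.
$$
In particular $m\in[0,R^2]^J$, so $U$ is admissible. Jensen's inequality, Proposition 3.1 and (3.2) yield
$$
\log\mathbb E_Ne^U=-\log\mathbb E_N^Ue^{-U}\le\mathbb E_N^UU=\frac\eta{R^2}\sum_q\operatorname{Var}_N^U(S_q)\le\frac{\eta t^2N}{18A_1}. \tag{3.3}
$$

*Step 3: the tail bound.* Let $\bar m=\sum_qm_q$. By Cauchy–Schwarz,
$$
U\ge\frac{\eta\,(S_\Lambda-\bar m)^2}{JR^2}.
$$
Thus $|S_\Lambda-\bar m|\ge tN/3$ implies $U\ge\eta t^2N/(9A_1)$. Markov's inequality and (3.3) give
$$
\mathbb P_N\big(|S_\Lambda-\bar m|\ge tN/3\big)\le e^{-cN},\qquad c=\frac{\eta t^2}{18A_1}.
$$
Since $|S_\Lambda-\bar m|\le A_1N$, it follows that $|\mathbb E_NS_\Lambda-\bar m|\le tN/3+A_1Ne^{-cN}\le2tN/3$ for large $N$. Combining the last two bounds proves the theorem. ∎

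## 4. The Correlation Inequality

### 4.1. Finite Sets of Sites

Let $E$ be a finite set with $2\le N\le|E|-2$, and let $a,b$ be positive functions on its $N$-element subsets. Fix distinct $x,y\in E$ and put $E_0=E\setminus\{x,y\}$. For $I,I'\subset\{x,y\}$ with $|I|=|I'|$, define
$$
W(I,I')=\sum_{T\subset E_0,\ |T|=N-|I|}a(T\cup I)\,b(T\cup I').
$$
We abbreviate $\{x\}$, $\{y\}$ and $\{x,y\}$ to $x$, $y$ and $xy$.

**Lemma 4.1.** *Suppose that $\mathsf A(z)=\sum_Ta(T)z^T$ and $\mathsf B(w)=\sum_Tb(T)w^{E\setminus T}$ are Lorentzian. Then*
$$
\Big|\sqrt{W(xy,xy)\,W(\emptyset,\emptyset)}-\sqrt{W(x,x)\,W(y,y)}\Big|\le\sqrt{W(x,y)\,W(y,x)}.
$$

*Proof.* Start from the product $\mathsf A(z)\mathsf B(w)$. For each $e\in E_0$, apply $\partial_{z_e}+\partial_{w_e}$ and then set $z_e=w_e=0$. A monomial $z^Tw^{E\setminus T'}$ survives precisely when it contains exactly one of $z_e,w_e$ for each $e\in E_0$. This means that $T\cap E_0=T'\cap E_0$. The resulting polynomial is
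$$
W(xy,xy)z_xz_y+W(\emptyset,\emptyset)w_xw_y+W(x,x)z_xw_y+W(y,y)z_yw_x+W(x,y)z_xw_x+W(y,x)z_yw_y.
$$
By Theorem 2.3 (ii) and (iii), its $4\times4$ Hessian has at most one positive eigenvalue. A positive determinant would then force all four eigenvalues to be negative. This is impossible because the trace is zero, so the determinant is at most zero.

Let $h_1,h_2,h_3$ be the three products under the square roots in the statement, in that order. The determinant equals
$$
h_1^2+h_2^2+h_3^2-2h_1h_2-2h_1h_3-2h_2h_3=\Big(h_3-(\sqrt{h_1}+\sqrt{h_2})^2\Big)\Big(h_3-(\sqrt{h_1}-\sqrt{h_2})^2\Big).
$$
Hence $h_3\ge(\sqrt{h_1}-\sqrt{h_2})^2$. ∎

### 4.2. Passage to the Continuum

**Proposition 4.2.** *Let $Q\in\mathcal Q_\kappa$ and let $U$ be admissible. For all $x\ne y$,*
$$
\Big|\sqrt{\rho_2(x,y)}-\sqrt{\rho(x)\rho(y)}\Big|\le\mathrm e\,\gamma(x,y).
$$

*Proof.* For integers $L,M\ge1$, let $E_0=(M^{-1}\mathbb Z^2\cap[-L,L]^2)\setminus\{x,y\}$ and $E=E_0\cup\{x,y\}$. We take $M$ so large that $|E|\ge N+2$. Write $\mathsf V(T)=\prod_{\{e,e'\}\subset T}|e-e'|$, the product running over unordered pairs of distinct points. For $|T|=N$, set
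$$
b(T)=\mathsf V(T)^\alpha\prod_{e\in T}\exp\big(-Q(e)/2\big),\qquad a(T)=\exp\big(U(T)\big)\,b(T).
$$
Then $a(T)b(T)=Zp(T)$. We verify the hypotheses of Lemma 4.1.

For $|T|=n-2$ with $n=N$, the Hessian of $\partial^T\mathsf A$ has entries of the form
$$
d(e)\,d(e')\,|e-e'|^\alpha\exp\big(D_eD_{e'}U(T)\big),
$$
where $d\ge0$ depends on $T$ and vanishes on $T$. By (N), the matrix without the factors $d$ is negative semidefinite on a hyperplane, so it has at most one positive eigenvalue. Multiplying on both sides by a diagonal matrix preserves this property. Thus $\mathsf A$ is Lorentzian by Theorem 2.3 (i).

For $\mathsf B$, we use the identity
$$
\mathsf V(E\setminus T')=\mathsf V(E)\,\mathsf V(T')\prod_{e\in T'}\ \prod_{e'\in E\setminus\{e\}}|e-e'|^{-1}.
$$
It shows that the coefficient of $w^{T'}$ in $\mathsf B$ is a constant times $\mathsf V(T')^\alpha$ times a product of positive one-point weights. The kernel $|x-y|^\alpha$ is of negative type, by Proposition 3.2 with $\psi=0$. The preceding argument with $n=|E|-N$ therefore shows that $\mathsf B$ is Lorentzian.

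Lemma 4.1 now applies. The summands of $W(x,y)$ satisfy
$$
a(T\cup x)\,b(T\cup y)=Z\sqrt{p(x,T)p(y,T)}\,\exp\Big(\tfrac12\big(D_xU(T)-D_yU(T)\big)\Big)\le\mathrm e\,Z\sqrt{p(x,T)p(y,T)}
$$
by (B), and the same bound holds for those of $W(y,x)$.

Multiply each $W(I,I')$ by $N!\,M^{-2(N-|I|)}/Z$. This multiplies the three products in Lemma 4.1 by the same factor, and it turns each $W(I,I')$ into a Riemann sum of a continuous non-negative function. Let $M\to\infty$ and then $L\to\infty$. The rescaled quantities $W(\emptyset,\emptyset)$, $W(x,x)$, $W(y,y)$ and $W(xy,xy)$ converge to $1$, $\rho(x)$, $\rho(y)$ and $\rho_2(x,y)$. The limits of $W(x,y)$ and $W(y,x)$ are at most $\mathrm e\,\gamma(x,y)$. ∎

## 5. Proof of Proposition 3.1

In this section $Q\in\mathcal Q_\kappa$ and $U$ is admissible. Expectations and covariances refer to $\mathbb P_N^U$. Constants depend only on $\beta$ and $\kappa$, and in Section 5.3 also on $f$.

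### 5.1. Local Bounds

**Lemma 5.1.** *We have $\rho\le C$. Moreover, $\mathbb E\,\xi(q)^2\le C$ for every unit square $q$.*

*Proof.* Fix $Y=(x_2,\dots,x_N)$ and set $h(x)=\beta\sum_{j\ge2}\log|x-x_j|-Q(x)$. As a function of $x$, the density $p(x,Y)$ is proportional to $\exp(h(x)+D_xU(Y))$.

On the circle of radius $\varrho$ around $x$, the mean of $\log|\cdot-x_j|$ is $\log\max\{\varrho,|x-x_j|\}$, and the mean of $Q$ is at most $Q(x)+\kappa\varrho^2/4$. Let $n(x,Y)$ be the number of $j\ge2$ with $|x_j-x|\le1$. The mean of $h$ over $B_3(x)\setminus B_2(x)$ is then at least
$$
h(x)+\beta\,n(x,Y)\log2-9\kappa/4.
$$
Jensen's inequality and (B) give
$$
2^{\beta n(x,Y)}p(x,Y)\le C\int_{B_3(x)}p(y,Y)\,\mathrm dy. \tag{5.1}
$$

Put $m_*=\sup_z\mathbb E\,\xi(B_{1/2}(z))\in(0,N]$, and let $B$ be a disc of radius $1/2$. Multiply (5.1) by $N$ and integrate over $Y$ and over $x\in B$. Since a disc of radius $3$ is covered by a bounded number of discs of radius $1/2$, we obtain
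$$
\mathbb E\big[\xi(B)\,2^{\beta(\xi(B)-1)}\big]\le Cm_*. \tag{5.2}
$$
The function $n\mapsto n2^{\beta(n-1)}$ is convex and increasing on $[0,\infty)$. Applying Jensen's inequality and taking the supremum over $B$ gives $m_*2^{\beta(m_*-1)}\le Cm_*$. Hence $m_*\le C$.

Now (5.2) bounds $\mathbb E\,\xi(B)^2$, and a covering gives the bound for unit squares. Integrating (5.1) over $Y$ alone gives $\rho(x)\le Cm_*$. ∎

Together with Proposition 4.2 and the bound $\gamma(x,y)\le\sqrt{\rho(x)\rho(y)}$, this yields
$$
|\rho_2(x,y)-\rho(x)\rho(y)|\le C\gamma(x,y),\qquad x\ne y. \tag{5.3}
$$

### 5.2. The Overlap

Let $q$ be a square of side $2^K$ with $K\ge2$. For $0\le j\le K$, let $\mathcal D_j$ be its partition into squares of side $2^j$, and put
$$
k_j(x,y)=4^{-j}\sum_{q'\in\mathcal D_j}\mathbf 1_{q'}(x)\mathbf 1_{q'}(y).
$$
This is the kernel of the orthogonal projection $\Pi_j$ of $L^2(q)$ onto the functions that are constant on each square of $\mathcal D_j$.

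**Lemma 5.2.** *We have*
$$
\sum_{j=1}^K\iint k_j(x,y)\gamma(x,y)\,\mathrm dx\,\mathrm dy\le C|q|\log^2K.
$$

*Proof. Step 1: moving one particle.* For $X=(x_1,\dots,x_N)$ with distinct coordinates, let $X^{i\to y}$ be obtained by replacing $x_i$ with $y$. Put $\ell_i(y)=\log\big(p(X^{i\to y})/p(X)\big)$. For positive numbers $a,b$ we have
$$
\sqrt{ab}=\frac{a+b}2\operatorname{sech}\Big(\frac12\log\frac ba\Big).
$$
By this identity and the symmetry of $k_j$ and $p$, the sum in the lemma equals $\mathbb E\,\mathsf T$, where
$$
\mathsf T=\sum_{j=1}^K\sum_{i=1}^N\int k_j(x_i,y)\operatorname{sech}\big(\ell_i(y)/2\big)\,\mathrm dy.
$$
We bound $\mathsf T$ for each fixed $X$. Define
$$
H(y)=\beta\sum_{l=1}^N\log|y-x_l|-Q(y),\qquad H_i=\beta\sum_{l\ne i}\log|x_i-x_l|-Q(x_i).
$$
The function $H$ does not depend on $i$, and (B) gives
$$
\big|\ell_i(y)-\big(H(y)-H_i-\beta\log|y-x_i|\big)\big|\le2. \tag{5.4}
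$$

*Step 2: integer labels.* Let $\tau=\beta\log2$, $\lambda(y)=\lfloor H(y)/\tau\rfloor$ and $\lambda_i=\lfloor H_i/\tau\rfloor$.

Fix $j$ and a particle $x_i\in q$. The points $y$ with $|y-x_i|<2^j/K$ contribute at most $\pi/K^2$ to the corresponding integral in $\mathsf T$. Those with $|\ell_i(y)|>2\log K$ contribute at most $2/K$. For every other $y$ with $k_j(x_i,y)\ne0$, we have $\big|\log|y-x_i|-j\log2\big|\le\log K$. For these $y$, (5.4) implies $|\lambda(y)-\lambda_i-j|\le C\log K$. Therefore
$$
\mathsf T\le4\xi(q)+\sum_{n\in\mathbb Z,\ |n|\le C\log K}\mathsf T_n, \tag{5.5}
$$
where
$$
\mathsf T_n=\sum_{j=1}^K\sum_i\int k_j(x_i,y)\,\mathbf 1\{\lambda(y)=\lambda_i+j+n\}\,\mathrm dy.
$$

*Step 3: cancellation between scales.* For $\theta\in[0,1]$, define two functions on $q$ by
$$
F_\theta=\sum_{q'\in\mathcal D_0}\mathbf 1_{q'}\sum_{i:\,x_i\in q'}e^{2\pi\mathrm i\theta\lambda_i},\qquad\widetilde F_\theta(y)=e^{2\pi\mathrm i\theta\lambda(y)}.
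$$
They satisfy $\|F_\theta\|_2^2\le\sum_{q'\in\mathcal D_0}\xi(q')^2$ and $\|\widetilde F_\theta\|_2^2=|q|$. Write the indicator in $\mathsf T_n$ as $\int_0^1e^{2\pi\mathrm i\theta(\lambda_i+j+n-\lambda(y))}\mathrm d\theta$. Since $k_j(\cdot,y)$ is constant on the squares of $\mathcal D_0$, we obtain
$$
\mathsf T_n=\int_0^1e^{2\pi\mathrm i\theta n}\big\langle\mathsf M_\theta F_\theta,\widetilde F_\theta\big\rangle_{L^2(q)}\mathrm d\theta,\qquad\mathsf M_\theta=\sum_{j=1}^Ke^{2\pi\mathrm i\theta j}\,\Pi_j.
$$
Set $\Pi_{K+1}=0$. The differences $\Pi_l-\Pi_{l+1}$ are mutually orthogonal projections, and
$$
\mathsf M_\theta=\sum_{l=1}^K\Big(\sum_{j=1}^le^{2\pi\mathrm i\theta j}\Big)(\Pi_l-\Pi_{l+1}).
$$
Hence $\|\mathsf M_\theta\|\le\min\{K,1/\sin(\pi\theta)\}$. Integrating over $\theta$ gives
$$
\mathsf T_n\le C\log K\,|q|^{1/2}\Big(\sum_{q'\in\mathcal D_0}\xi(q')^2\Big)^{1/2}.
$$
By Lemma 5.1 and Jensen's inequality, $\mathbb E\,\mathsf T_n\le C|q|\log K$ and $\mathbb E\,\xi(q)\le C|q|$. Inserting these bounds into (5.5) completes the proof. ∎

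### 5.3. Local Observables

Let $\operatorname{supp}f\subset B_r$. Since (5.3) holds for a whole class of potentials, it also controls the non-linear observables $G_u$.

**Lemma 5.3.** *If $|u-v|>2r$, then*
$$
|\operatorname{Cov}(G_u,G_v)|\le C\iint f_u(x)f_v(y)\gamma(x,y)\,\mathrm dx\,\mathrm dy.
$$

*Proof.* For $\sigma=(\sigma_1,\sigma_2)\in[0,1]^2$, let $\mathcal Z(\sigma)=\mathbb E\,e^{-\sigma_1\xi(f_u)-\sigma_2\xi(f_v)}$. By Jensen's inequality and Lemma 5.1, $1/C\le\mathcal Z(\sigma)\le1$.

We mark with a superscript $\sigma$ the objects associated with the same $U$ and the potential $Q+\sigma_1f_u+\sigma_2f_v$. This potential belongs to $\mathcal Q_{\kappa'}$ with $\kappa'=\kappa+2\|\Delta f\|_\infty$. Since $f\ge0$, we have $p^\sigma\le p/\mathcal Z(\sigma)$, and hence $\gamma^\sigma\le C\gamma$.

The supports of $f_u$ and $f_v$ are disjoint, so
$$
\partial_{\sigma_1}\partial_{\sigma_2}\log\mathcal Z(\sigma)=\iint f_u(x)f_v(y)\big(\rho_2^\sigma(x,y)-\rho^\sigma(x)\rho^\sigma(y)\big)\,\mathrm dx\,\mathrm dy.
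$$
We apply (5.3) with $\kappa'$ and integrate over $[0,1]^2$ to obtain
$$
\big|\log\mathbb E[G_uG_v]-\log\big(\mathbb EG_u\,\mathbb EG_v\big)\big|\le C\iint f_u(x)f_v(y)\gamma(x,y)\,\mathrm dx\,\mathrm dy.
$$
The claim follows because $|a-b|\le|\log a-\log b|$ for $a,b\in(0,1]$. ∎

*Proof of Proposition 3.1.* For $1\le j\le K$, Cauchy–Schwarz gives
$$
\operatorname{Var}(S_{\Lambda\cap q})\le\frac{|q|}{4^j}\sum_{q'\in\mathcal D_j}\operatorname{Var}(S_{\Lambda\cap q'})\le|q|\iint k_j(u,v)\,|\operatorname{Cov}(G_u,G_v)|\,\mathrm du\,\mathrm dv.
$$
Fix $q'\in\mathcal D_j$. Consider the pairs $(u,v)\in q'\times q'$ for which $|u-v|\le2r$, or for which one of the two points lies within distance $r$ of $\partial q'$. They form a set of measure at most $C8^j$, on which we bound the covariance by $1$.

For all other pairs, Lemma 5.3 applies, and $f_u,f_v$ are supported in $q'$. Integrating over $u$ and $v$ gives a contribution of at most $C\|f\|_1^2\iint_{q'\times q'}\gamma$. Summing over $q'$, we find
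$$
\operatorname{Var}(S_{\Lambda\cap q})\le C2^{-j}|q|^2+C|q|\iint k_j(x,y)\gamma(x,y)\,\mathrm dx\,\mathrm dy.
$$
Averaging over $j=1,\dots,K$ and applying Lemma 5.2 proves the proposition. ∎

## 6. Proof of Proposition 3.2

Constants in this section depend only on $\alpha$ and $D$. Let $s=1+\alpha/2\in(1,2)$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. For a finitely supported complex measure $\nu$, put
$$
\hat\nu(k)=\int e^{-\mathrm ik\cdot x}\nu(\mathrm dx),\qquad\|\nu\|^2=\int_{\mathbb R^2}|\hat\nu(k)|^2\langle k\rangle^{-2s}\,\mathrm dk<\infty.
$$
We compare the unperturbed quadratic form and the perturbation with this norm.

### 6.1. The Unperturbed Form

We use the classical representation, see [Sch38],
$$
|z|^\alpha=c_\alpha\int_{\mathbb R^2}(1-\cos k\cdot z)\,|k|^{-2s}\,\mathrm dk,\qquad c_\alpha>0.
$$
It follows from scaling and rotation invariance. For real $\nu$ of total mass zero, it gives
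$$
\iint|x-y|^\alpha\,\nu(\mathrm dx)\nu(\mathrm dy)=-c_\alpha\int|\hat\nu(k)|^2|k|^{-2s}\,\mathrm dk\le-c_\alpha\|\nu\|^2. \tag{6.1}
$$

### 6.2. The Perturbation

Fix real functions $\chi\in C_c^\infty(B_{D+2})$ and $\omega\in C_c^\infty(\mathbb R^2)$ with $\chi=1$ on $B_{D+1}$ and $\omega=1$ on $B_{2D+4}$. Write $\chi_z=\chi(\cdot-z)$, $g(z)=|z|^\alpha\omega(z)$ and $\mathsf e_l(x)=e^{\mathrm il\cdot x}$.

**Lemma 6.2.** *For finitely supported complex measures $\nu,\nu'$ and $l\in\mathbb R^2$,*

*(i) $\big|\iint g(x-y)\,\nu(\mathrm dx)\nu'(\mathrm dy)\big|\le C\|\nu\|\|\nu'\|$;*

*(ii) $\|\mathsf e_l\nu\|\le C\langle l\rangle^s\|\nu\|$;*

*(iii) $\int\|\chi_z\nu\|^2\,\mathrm dz\le C\|\nu\|^2$.*

*Proof.* (i) Using a smooth dyadic partition of unity, write $g=\sum_{n\ge-n_0}g_n$, where $n_0=n_0(D)$ and $g_n$ is supported where $|z|$ is comparable to $2^{-n}$. Scaling gives $|\hat g_n(k)|\le C2^{-n(2+\alpha)}\langle2^{-n}k\rangle^{-4}$. Summing over $n$, we obtain $|\hat g(k)|\le C\langle k\rangle^{-2s}$. Fourier inversion and Cauchy–Schwarz prove (i).

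(ii) This follows from Peetre's inequality $\langle k\rangle^{-2s}\le2^s\langle l\rangle^{2s}\langle k\pm l\rangle^{-2s}$.

(iii) Plancherel's identity in the variable $z$ gives
$$
\int|\widehat{\chi_z\nu}(k)|^2\,\mathrm dz=(2\pi)^{-2}\int|\hat\chi(l)|^2|\hat\nu(k+l)|^2\,\mathrm dl.
$$
Multiply by $\langle k\rangle^{-2s}$ and integrate over $k$. Peetre's inequality and the rapid decay of $\hat\chi$ give (iii). ∎

*Proof of Proposition 3.2.* Let $\nu$ be a finitely supported real measure of total mass zero. Fix $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$, and put $\psi_z(x,y)=\zeta(x-z)\psi(x,y)$. Then $\psi=\int\psi_z\,\mathrm dz$, and $\psi_z$ is supported in $B_{D+1}(z)\times B_{D+1}(z)$.

Expand $\psi_z$ in a Fourier series on the cube of side $2D+6$ centered at $(z,z)$. For all $x,y\in\mathbb R^2$ this gives
$$
\psi_z(x,y)=\chi_z(x)\chi_z(y)\sum_{l,l'}c_{z,l,l'}\,\mathsf e_l(x)\mathsf e_{l'}(y),\qquad|c_{z,l,l'}|\le C\varepsilon(1+|l|+|l'|)^{-10},
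$$
where $l$ and $l'$ range over $\frac\pi{D+3}\mathbb Z^2$. On the support of $\chi_z(x)\chi_z(y)$ we have $|x-y|^\alpha=g(x-y)$. Lemma 6.2 (i) and (ii) therefore yield
$$
\Big|\iint|x-y|^\alpha\psi_z(x,y)\,\nu(\mathrm dx)\nu(\mathrm dy)\Big|\le C\varepsilon\|\chi_z\nu\|^2\sum_{l,l'}\frac{\langle l\rangle^s\langle l'\rangle^s}{(1+|l|+|l'|)^{10}}.
$$
The sum runs over a four-dimensional lattice and converges because $s<2$. Integrating over $z$ and using Lemma 6.2 (iii), we obtain
$$
\Big|\iint|x-y|^\alpha\psi(x,y)\,\nu(\mathrm dx)\nu(\mathrm dy)\Big|\le C\varepsilon\|\nu\|^2.
$$
If $C\varepsilon\le c_\alpha$, this estimate and (6.1) show that $|x-y|^\alpha(1+\psi(x,y))$ is of negative type. ∎

**Remark 6.1.** For $\alpha=2$, the form on the left of (6.1) vanishes on every measure with zero mass and zero dipole moment, so there is no coercivity to absorb the perturbation. For $\alpha>2$, the kernel $|x-y|^\alpha$ is not of negative type. The method therefore does not decide uniqueness for $\beta\ge4$.

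## References

[ALOV24] N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant. Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid. *Ann. of Math.* 199 (2024).

[AOV21] N. Anari, S. Oveis Gharan and C. Vinzant. Log-concave polynomials, I: Entropy and a deterministic approximation algorithm for counting bases of matroids. *Duke Math. J.* 170 (2021).

[AS21] S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. *Ann. Probab.* 49 (2021).

[BH20] P. Brändén and J. Huh. Lorentzian polynomials. *Ann. of Math.* 192 (2020).

[BL26] J. Boursier and T. Leblé. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174 (2026).

[CLWH82] J.-M. Caillol, D. Levesque, J.-J. Weis and J.-P. Hansen. A Monte Carlo study of the classical two-dimensional one-component plasma. *J. Stat. Phys.* 28 (1982).

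[EHL21] M. Erbar, M. Huesmann and T. Leblé. The one-dimensional log-gas free energy has a unique minimizer. *Comm. Pure Appl. Math.* 74 (2021).

[GM87] S. M. Girvin and A. H. MacDonald. Off-diagonal long-range order, oblique confinement, and the fractional quantum Hall effect. *Phys. Rev. Lett.* 58 (1987).

[Isr79] R. B. Israel. *Convexity in the Theory of Lattice Gases.* Princeton University Press, 1979.

[Leb24] T. Leblé. DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP. arXiv:2410.04958 (2024).

[Lew22] M. Lewin. Coulomb and Riesz gases: The known and the unknown. *J. Math. Phys.* 63 (2022).

[LS17] T. Leblé and S. Serfaty. Large deviation principle for empirical fields of Log and Riesz gases. *Invent. Math.* 210 (2017).

[OAI26] OpenAI. Approximate counting of common bases of two matroids. Preprint, github.com/openai/math (2026).

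[Sch38] I. J. Schoenberg. Metric spaces and positive definite functions. *Trans. Amer. Math. Soc.* 44 (1938).

[Tho24] E. Thoma. Overcrowding and separation estimates for the Coulomb gas. *Comm. Pure Appl. Math.* 77 (2024).

[Zha26] A. Zhang. Almost-optimal CLT for G$\beta$E via Lorentzian polynomials. arXiv:2610.24211 (2026).
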